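\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\Alg}{\mathtt{Alg}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wh}{\widehat}

\newenvironment{thm}[1]{\label{#1}\textbf{Theorem.\ }\itshape}{\par}
\newenvironment{prop}[1]{\label{#1}\textbf{Proposition.\ }\itshape}{\par}
\newenvironment{lem}[1]{\label{#1}\textbf{Lemma.\ }\itshape}{\par}
\newenvironment{cor}[1]{\label{#1}\textbf{Corollary.\ }\itshape}{\par}
\newenvironment{defn}[1]{\label{#1}\textbf{Definition.\ }}{\par}
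\newenvironment{exa}[1]{\label{#1}\textbf{Example.\ }}{\par}

\begin{document}

\title[Realization of integral homotopy types]{Fermat's little theorem and realization of integral homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Let $R$ be a commutative ring, and let $\Alg(R)$ be the $\infty$-category of
$E_\infty$-algebras in complexes of $R$-modules. Its objects are the virtual
commutative algebras of Hinich~\cite{H1}, and the model category constructed
there presents it~\cite{H2}. Mandell~\cite{M2} used this model category to
prove that a nilpotent space $X$ of finite type is determined by its cochain
algebra $C^*(X;\Z)\in\Alg(\Z)$.

Here we solve the complementary problem, and determine which algebras are of
this form. Together with Mandell's theorem, this classifies nilpotent homotopy
types of finite type by $E_\infty$-algebras over $\Z$ carrying no additional
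structure.

For $A\in\Alg(\Z)$ and a space $K$, let $K\otimes A$ be the colimit in
$\Alg(\Z)$ of the constant diagram $A$ indexed by $K$. This is the Hochschild
complex when $K=S^1$, and the higher Hochschild complex~\cite{P} in general.
Each prime $p$ then gives an ordinary commutative ring
$$ R_p(K,A)=H^0\bigl((K\otimes A)\otimes\F_p\bigr). $$
In the simply connected case the answer reads as follows.

\subsection{}
\begin{thm}{intro-th}
Let $A\in\Alg(\Z)$ have finitely generated cohomology groups, with
$H^{<0}(A)=0$, $H^0(A)=\Z$, $H^1(A)=0$ and $H^2(A)$ torsion free. Then $A$ is
equivalent to the cochain algebra of a simply connected space of finite type
if and only if Fermat's little theorem
$$ a^p=a $$
holds in $R_p(K,A)$ for all primes $p$ and all finite complexes $K$.
\end{thm}

\medskip
Theorem~\ref{main} is more general. It covers nilpotent spaces and arbitrary
homotopy coherent diagrams of them, for instance group actions. It also
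contains a Hasse principle: a diagram of nilpotent algebras is realizable as
soon as each of its reductions modulo $p$ is. Algebras of infinite type and
non-nilpotent algebras are not treated.

\subsection{Earlier work}
Over $\Q$ every simply connected algebra of finite type comes from a
space~\cite{S}. Over $\overline{\F}_p$ the realizable algebras are described by
the Characterization Theorem of~\cite{M1}: the cohomology must be spanned by
classes fixed by the operation $P^0$. Lurie~\cite{L} extended this to pro-$p$
spaces, and Bachmann and Burklund~\cite{BB} to coalgebras.

Over $\F_p$ and over $\Z$ the cochain functor is not full, and cochain algebras
have Galois twisted forms. No condition on the mod $p$ cohomology and its
operations can describe the image, see Example~\ref{ex1}. The known models over
these rings equip the algebra with more structure. Kriz~\cite{K} uses
cosimplicial $p$-Boolean algebras. Ekedahl~\cite{E}, Horel~\cite{Ho} and
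Kubrak--Shuklin--Zakharov~\cite{KSZ} use binomial operations. Yuan~\cite{Y} and
Antieau~\cite{An} use coherent trivializations of Frobenius maps.

The idea that a space is an algebra with trivial Frobenius belongs to these
authors. Our contribution is that, for a bare $E_\infty$-algebra, realizability
is decided by an identity in ordinary rings. We know of no earlier description
of the image of the integral cochain functor by a property of the algebra.

Section~\ref{integers} adapts the arithmetic square argument of~\cite{M2};
similar gluings occur in~\cite{Y,An}. The first step in the proof of
Proposition~\ref{spheres} is the finite type case of the tilting of
Burklund and Subramanian~\cite{BS}.

\subsection{Content of Sections}
Section~\ref{digest} lists the facts of $p$-adic homotopy theory that we use.
Section~\ref{sec-main} states the Main theorem and carries out the part of the
proof concerning a single prime. The primes are assembled in
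Section~\ref{integers}. Section~\ref{appl} contains consequences, including a
version for ring spectra, and examples of algebras which are not realizable.

\section{$p$-adic homotopy theory: a digest of~\cite{M1} and~\cite{L}}
\label{digest}

\subsection{Conventions}
Complexes are graded cohomologically. Limits, colimits, fibres and tensor
products are derived. We write $A/p=A\otimes\F_p$ and $k=\overline{\F}_p$.
A complex {\em lies in degrees $\geq d$} if its cohomology does.
An $\F_p$-algebra in which $a^p=a$ for all $a$ is called {\em $p$-Boolean}.
It is a filtered union of finite products of copies of $\F_p$.

The $\infty$-category of spaces is denoted by $\CS$. Its full subcategory of
connected nilpotent spaces of finite type is denoted by $\CN$.

If a group $G$ acts on a group $\pi$, put $[t,\alpha]=t(\alpha)\alpha^{-1}$,
$\Gamma_1\pi=\pi$ and $\Gamma_{j+1}\pi=[G,\Gamma_j\pi]$. The action has
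{\em class $\leq c$} if $\Gamma_{c+1}\pi=1$. For pro-$p$ groups we replace the
$\Gamma_j\pi$ by their closures. This does not change the class.

\subsection{The operation $P^0$}
\label{p0}
For $A\in\Alg(k)$ there is a natural Frobenius-semilinear operation
$P^0:H^i(A)\to H^i(A)$, equal to the $p$-th power for $i=0$
(see~\cite{May} and~\cite{L}, \S2.2). It is stable, that is, it commutes with
the connecting maps of pullback squares of algebras.

The fibre $J$ of a map $B\to A$ is the augmentation ideal of $k\times_AB$.
So $P^0$ acts on $H^*(J)$, naturally in the arrow $B\to A$ and compatibly with
its long exact sequence.

A finite dimensional $k$-space $H$ with a Frobenius-semilinear operator $P^0$
decomposes as $H_s\oplus H_n$, where $H_s$ has a basis of fixed vectors and
$P^0$ is nilpotent on $H_n$. In particular $1-P^0$ is surjective on $H$.

\subsection{Pro-$p$ spaces}
A space is {\em $p$-finite} if it has finitely many components, each with
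finitely many nonzero homotopy groups, all of them finite $p$-groups.
Let $\CS_p$ be the $\infty$-category of pro-objects $X=\{X_\alpha\}$ in
$p$-finite spaces. Put
$$ |X|=\lim X_\alpha,\qquad C^*(X;R)=\colim C^*(X_\alpha;R)
\quad\text{for }R=\Z/p^j,\ k. $$
The functor $X\mapsto|X|$ has a left adjoint $Z\mapsto\wh Z_p$, and
$C^*(\wh Z_p;\F_p)=C^*(Z;\F_p)$.

A connected space has {\em finite $\Z_p$-type} if its Postnikov tower can be
refined to a tower of principal fibrations with fibres $K(\pi,n)$, finitely many
for each $n$, where the $\pi$ are finitely generated $\Z_p$-modules.

\subsubsection{}
\begin{prop}{prop-spaces}
{\rm (see~\cite{L}, Section~3, and~\cite{BK}, Ch.~VI)}

1. The functor $X\mapsto|X|$ is conservative. One has
$\pi_0|X|=\lim\pi_0X_\alpha$, and $\pi_n|X|=\lim\pi_nX_\alpha$ at any base point.

2. If $Z$ has finite $\Z_p$-type, then the groups $H_i(Z;\F_p)$ are finite and
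$Z\to|\wh Z_p|$ is an equivalence.

3. If $Z\in\CN$, then $|\wh Z_p|$ is the usual $p$-completion of $Z$. It has
finite $\Z_p$-type, and its homotopy groups are the pro-$p$ completions of those
of $Z$.
\end{prop}

\subsection{Cochains}
Following~\cite{L}, call $A\in\Alg(k)$ {\em solvable} if the map
$k\otimes_{\F_p}\Ker(1-P^0)\to H^*(A)$ is bijective.

\subsubsection{}
\begin{thm}{mandell}
{\rm (see~\cite{M1}, Main Theorem and Thm.~6.2; \cite{L}, Section~2 and
Thm.~3.5.8)}

1. The functor $C^*(-;k):\CS_p^{\op}\to\Alg(k)$ is fully faithful and preserves
colimits. Its essential image consists of the solvable algebras.

2. For $A\in\Alg(k)$ and $n\geq1$, the space $\Map(C^*(K(\Z/p,n);k),A)$ is the
fibre of a natural self-map of $\Omega^\infty(A[n])$ which induces $1-P^0$ on
homotopy groups.

3. For $X\in\CS_p$ the $E_\infty$ cotangent complex of $C^*(X;\F_p)$ over $\F_p$
vanishes.
\end{thm}

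\medskip
Since $C^*(X;k)=C^*(X;\F_p)\otimes_{\F_p}k$, the functor
$C^*(-;\F_p):\CS_p^{\op}\to\Alg(\F_p)$ preserves colimits as well.
Note also that $\Map(C^*(X;k),k)=|X|$, and that $H^0(X;k)$ is the ring of
locally constant $k$-valued functions on the profinite set $\pi_0|X|$.

\section{Main theorem}
\label{sec-main}

\subsection{}
We first fix the class of algebras and the notation for diagrams.

\subsubsection{}
\begin{defn}{def-ft}
An algebra $A\in\Alg(\Z)$ is {\em connected of finite type} if all $H^i(A)$ are
finitely generated, and $H^{<0}(A/p)=0$, $H^0(A/p)=\F_p$ for every $p$.
\end{defn}

\subsubsection{}
Let $K_{n,c}$ be the wedge of $S^n$ and $c$ circles. Let $\alpha$ be the class
of the sphere, and let $t_1,\ldots,t_c$ be the classes of the circles. The element
$[t_1,[t_2,\ldots[t_c,\alpha]\ldots]]$ defines a map $w_{n,c}:S^n\to K_{n,c}$.

\begin{defn}{def-nil}
The algebra $A$ is {\em nilpotent} if for each $n\geq1$ there is $c$ such that,
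for all $p$, the map $w_{n,c}$ and the constant map induce the same homomorphism
$R_p(S^n,A)\to R_p(K_{n,c},A)$.
\end{defn}

\subsubsection{}
Let $I$ be a small $\infty$-category. Diagrams $A:I^{\op}\to\Alg(R)$ and
$K:I\to\CS$ have a weighted colimit $K\otimes_IA\in\Alg(R)$. It is characterized
by
\begin{equation}
\Map(K\otimes_IA,B)=\Map_I(K,\Map(A,B))=\Map_{I^{\op}}(A,C^*(K;B)).
\label{adj}
\end{equation}
It commutes with base change and with colimits in $K$. For $K=\Map_I(i,-)$ it
equals $A(i)$.

Call $K$ {\em finite} if it is built from the diagrams $\Map_I(i,-)$ by finite
colimits. Every $K$ is a filtered colimit of finite diagrams. For $R=\Z$ we put
$R_p(K,A)=H^0(K\otimes_IA/p)$.

\subsubsection{}
\begin{thm}{main}
Let $A:I^{\op}\to\Alg(\Z)$ be a diagram of connected algebras of finite type.
The following conditions are equivalent.

(a) $A\simeq C^*(X;\Z)$ for some diagram $X:I\to\CN$.

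(b) The algebras $A(i)$ are nilpotent, and for each $p$ there is a diagram
$Y:I\to\CS$ with $A/p\simeq C^*(Y;\F_p)$.

(c) The algebras $A(i)$ are nilpotent, and the ring $R_p(K,A)$ is $p$-Boolean for
each $p$ and each finite $K:I\to\CS$.

If $H^1(A(i)/p)=0$ for all $i$ and $p$, then nilpotence can be omitted from (b)
and (c), and the spaces $X(i)$ are simply connected.
\end{thm}

\medskip
Theorem~\ref{intro-th} is the last assertion for $I$ a point.

\subsection{Proof of the theorem}
We reduce the theorem to Propositions~\ref{spheres}, \ref{finiteness},
\ref{descent} and Theorem~\ref{gluing}, which are proved afterwards.

\subsubsection{}
\label{meaning}
Let $A$ be a single connected algebra of finite type. Suppose that
$A\otimes k\simeq C^*(X_p;k)$ for some $X_p\in\CS_p$, for every $p$.
By Theorem~\ref{mandell}(1), $R_p(K,A)\otimes_{\F_p}k$ is the ring of locally
constant functions on the profinite set $[K,|X_p|]$. Such functions separate
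points. An element of a homotopy group is trivial if and only if it is freely
null-homotopic. Hence $A$ is nilpotent if and only if the following holds.

\medskip
(N) For each $n\geq1$, the class of the action of $\pi_1|X_p|$ on $\pi_n|X_p|$
is finite and bounded independently of $p$.

\medskip
If $H^1(A/p)=0$ for all $p$, then the pro-$p$ groups $\pi_1|X_p|$ are trivial,
so (N) holds. Also, a space in $\CN$ with $H^1(-;\F_p)=0$ for all $p$ is simply
connected. Nilpotence is used below only after the $X_p$ have been constructed,
so this accounts for the last assertion of the theorem.

\subsubsection{}
(a)$\Rightarrow$(b). Take $Y=X$. Condition (N) holds by
Proposition~\ref{prop-spaces}(3).

\subsubsection{}
\label{b-c}
(b)$\Rightarrow$(c). We have $A/p\simeq C^*(\wh Y_p;\F_p)$. The functor
$C^*(-;\F_p)$ on $\CS_p^{\op}$ preserves colimits, so $K\otimes_IA/p$ is the
cochain algebra of a pro-$p$ space. Its $H^0$ is a ring of $\F_p$-valued
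functions.

\subsubsection{}
\label{c-a}
(c)$\Rightarrow$(a). Fix $p$. Taking $K=S^m\times\Map_I(i,-)$, we see that the
rings $R_p(S^m,A(i))\otimes_{\F_p}k$ are reduced. By Proposition~\ref{spheres}
the algebras $A(i)\otimes k$ are solvable. Therefore
$A\otimes k\simeq C^*(X_p;k)$ for a diagram $X_p:I\to\CS_p$.

Put $T=|X_p|=\Map(A/p,k)$. By~\ref{meaning} the spaces $T(i)$ are nilpotent.
By Proposition~\ref{finiteness} they have finite $\Z_p$-type, and
$\wh T_p\simeq X_p$. Consequently both maps
\begin{equation}
A\otimes k\lra C^*(T;k)\longleftarrow C^*(T;\F_p)\otimes_{\F_p}k
\label{taut}
\end{equation}
are equivalences.

Consider $B=T\otimes_IA/p\in\Alg(\F_p)$. The algebra $B\otimes_{\F_p}k$ is a
colimit of solvable algebras, so it is solvable. The ring $H^0(B)$ is a filtered
colimit of rings $R_p(K,A)$ with $K$ finite, so it is $p$-Boolean.
Under~(\ref{adj}), the identity of $T$ and the first map in~(\ref{taut})
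correspond to one and the same map $\varepsilon:B\to k$. By
Proposition~\ref{descent} it factors through $\F_p$.

Applying~(\ref{adj}) again, we obtain a map of diagrams $A/p\to C^*(T;\F_p)$.
By~(\ref{taut}) it becomes an equivalence over $k$. Thus we have an equivalence
$$ \theta_p:A/p\simeq C^*(T;\F_p)\simeq C^*(X_p;\F_p). $$
The collection $(A,X_p,\theta_p)$ is a diagram in the category $\CD$
of~\ref{def-d}. By Theorem~\ref{gluing} it comes from a diagram $X:I\to\CN$.
\qed

\subsection{Spheres and solvability}
In this subsection all algebras and all operations $K\otimes-$ are over $k$.
An algebra is called {\em connected} if $H^{<0}=0$ and $H^0=k$. No augmentation
is assumed.

\subsubsection{}
\begin{lem}{bar}
Let $f:B\to A$ be a map of connected algebras whose fibre $J$ lies in degrees
$\geq d$, where $d\geq1$. Let $J'$ be the fibre of the multiplication
$A\otimes_BA\to A$. Then $J'$ lies in degrees $\geq d-1$, and there is an
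injection $H^d(J)\to H^{d-1}(J')$ commuting with $P^0$.
\end{lem}

\begin{proof}
If $B$-modules $M$ and $N$ lie in degrees $\geq a$ and $\geq b$, then
$M\otimes_BN$ lies in degrees $\geq a+b$. Indeed, the bar construction has an
exhaustive filtration with layers
$M\otimes_k(\overline B[1])^{\otimes j}\otimes_kN$, where the cone $\overline B$
of $k\to B$ lies in degrees $\geq1$.

Let $s:A\to A\otimes_BA$ be the base change of $f$. Its fibre
$J''=A\otimes_BJ$ lies in degrees $\geq d$. The pushout square is a map of
arrows from $f$ to $s$. The induced map $J\to J''$ has fibre $J\otimes_BJ$,
which lies in degrees $\geq2d>d$. So $H^d(J)\to H^d(J'')$ is injective.

Since $s$ is a section of the multiplication, the composite
$$ H^{j-1}(J')\lra H^{j-1}(A\otimes_BA)\overset{\partial}{\lra}H^j(J'') $$
is bijective for all $j$. All these maps commute with $P^0$ by~\ref{p0}.
\end{proof}

\subsubsection{}
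\begin{prop}{spheres}
Let $A\in\Alg(k)$ be connected, with all $H^i(A)$ finite dimensional. If the
rings $H^0(S^m\otimes A)$, $m\geq1$, are reduced, then $A$ is solvable.
\end{prop}

\begin{proof}
1. The functor $Y\mapsto\Map(C^*(Y;k),A)$ on $p$-finite spaces preserves finite
limits. So it is pro-represented by some $X\in\CS_p$. This gives a map
$C^*(X;k)\to A$ which induces an equivalence on maps out of $C^*(Y;k)$ for every
$p$-finite $Y$.

Take $Y=K(\Z/p,n)$ and apply Theorem~\ref{mandell}(2). The operator $1-P^0$ is
surjective on $H^*(X;k)$ and on $H^*(A)$. Hence $H^*(X;k)\to H^*(A)$ is bijective
on fixed vectors. It therefore identifies $H^*(X;k)$ with the summand $H^*(A)_s$
of~\ref{p0}.

2. Suppose that $A$ is not solvable. Choose $a\in H^m(A)$ with $a\neq0$ and
$P^0a=0$, where $m$ is as small as possible. Then $m\geq1$. Put
$$ B=C^*(\tau_{\leq m-1}X;k), $$
the Postnikov truncation being taken levelwise. The map $B\to C^*(X;k)\to A$ is
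bijective on $H^i$ for $i<m$. It is injective on $H^m$, with image contained in
$H^m(A)_s$. So its fibre $J$ lies in degrees $\geq m+1$, and
$\partial a\in H^{m+1}(J)$ is a nonzero class killed by $P^0$.

3. Let $A_j$ be the tensor of $A$ with $S^j$ in the category of $B$-algebras.
Thus $A_0=A\otimes_BA$ and $A_{j+1}=A\otimes_{A_j}A$. As a complex
$A_j=A\oplus J_j$, where $J_j$ is the fibre of $A_j\to A$.

Apply Lemma~\ref{bar} to $B\to A$, and then to $A_j\to A$ for $j=0,\ldots,m-1$.
By induction $J_j$ lies in degrees $\geq m-j$, and $H^{m-j}(J_j)$ contains a
nonzero class killed by $P^0$. In particular $A_j$ is connected for $j<m$, so
the lemma applies at each step. For $j=m$ we obtain a nonzero element of
$H^0(A_m)$ whose $p$-th power is zero.

4. One has $A_m=(S^m\otimes A)\otimes_{S^m\otimes B}B$. For an $(m-1)$-truncated
space $Y$, the inclusion of constant maps $Y\to\Map(S^m,Y)$ is an equivalence.
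By Theorem~\ref{mandell}(1) this gives $S^m\otimes B\simeq B$. Thus
$A_m\simeq S^m\otimes A$, and the ring $H^0(S^m\otimes A)$ is not reduced.
\end{proof}

\subsection{Finiteness}

\subsubsection{}
\label{hurewicz}
We will use the relative Hurewicz theorem in the following form. Let $T\to Z$
be a map of connected spaces whose fibre $V$ is $(n-1)$-connected, $n\geq1$.
For any abelian group $N$, one has $H^i(Z,T;N)=0$ for $i\leq n$, and
$$ H^{n+1}(Z,T;N)=\Hom(\pi_nV,N)^{\pi_1T}. $$

\subsubsection{}
\begin{prop}{finiteness}
Let $X\in\CS_p$ have finite groups $H^i(X;\F_p)$, and let $T=|X|$ be connected
and nilpotent. Then $T$ has finite $\Z_p$-type, and $\wh T_p\to X$ is an
equivalence.
\end{prop}

\begin{proof}
The second assertion follows from the first by
Proposition~\ref{prop-spaces}(1),(2). For the first, it suffices to show that
each pro-$p$ group $\pi_nT$ is topologically finitely generated. Indeed, the
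finitely many nonzero quotients $\Gamma_j\pi_nT/\Gamma_{j+1}\pi_nT$ are then
finitely generated $\Z_p$-modules.

We may assume that the $X_\alpha$ are pointed and connected. We argue by
induction on $n$. By the inductive hypothesis, the proposition holds for
$X'=\tau_{\leq n-1}X$. So $X'$ has finite cohomology groups, and
$H^{n+1}(X',X;\F_p)$ is finite.

Apply~\ref{hurewicz} to the maps $X_\alpha\to\tau_{\leq n-1}X_\alpha$ and pass to
the colimit. We find that there are only finitely many continuous
$\pi_1T$-invariant homomorphisms $\pi_nT\to\F_p$. For $n=1$ this is the claim.
For $n>1$ it shows that $\pi_nT/\Gamma_2\pi_nT$ is a finitely generated
$\Z_p$-module. Since $\pi_1T$ is topologically finitely generated, the same
follows for every $\Gamma_j\pi_nT/\Gamma_{j+1}\pi_nT$. The claim follows by
nilpotence.
\end{proof}

\subsection{Descent to $\F_p$}

\subsubsection{}
\begin{prop}{descent}
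Let $B\in\Alg(\F_p)$ be such that $B\otimes_{\F_p}k$ is solvable, and let $F$ be
the Frobenius automorphism of $k$. The ring $H^0(B)$ is $p$-Boolean if and only
if $F$ acts trivially on $\pi_0\Map(B,k)$. In this case every map $B\to k$
factors through $\F_p$ up to homotopy.
\end{prop}

\begin{proof}
Write $B\otimes_{\F_p}k=C^*(Y;k)$. Then $\Map(B,k)=|Y|$, and
$H^0(B)\otimes_{\F_p}k$ is the ring of locally constant functions on
$\pi_0|Y|$. So $\pi_0\Map(B,k)$ is the set of ring homomorphisms $H^0(B)\to k$,
and these homomorphisms separate the elements of $H^0(B)$. This gives the first
assertion.

The Artin--Schreier sequence $0\to\F_p\to k\overset{1-F}{\lra}k\to0$ shows that
$\F_p$ is the equalizer of $\id$ and $F$ in the $\infty$-category $\Alg(\F_p)$.
Hence a homotopy between $\varepsilon:B\to k$ and $F\varepsilon$ defines a lift
of $\varepsilon$ to $\F_p$.
\end{proof}

Only one homotopy has to be chosen here, since $\F_p$ is an equalizer. This is
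why no coherence conditions appear in Theorem~\ref{main}.

\section{Passage to the integers}
\label{integers}

\subsection{}
\label{def-d}
Consider the fibre product of $\infty$-categories
$$ \Alg(\Z)\times_{\prod_p\Alg(\F_p)}\prod_p\CS_p^{\op}. $$
Its objects are collections $D=(A,X_p,\theta_p)$, where
$\theta_p:A/p\simeq C^*(X_p;\F_p)$. Let $\CD$ be the full subcategory of those
$D$ for which $A$ is connected of finite type and condition (N)
of~\ref{meaning} holds. There is a functor
$$ \Phi:\CN^{\op}\to\CD,\qquad \Phi(Z)=(C^*(Z;\Z),\wh Z_p,\mathrm{can}). $$

\subsubsection{}
\begin{thm}{gluing}
The functor $\Phi$ is an equivalence.
\end{thm}

\medskip
The proof occupies the rest of this Section. Fix $D\in\CD$ and put
$h_D(Z)=\Map_{\CD}(\Phi(Z),D)$. Explicitly,
\begin{equation}
h_D(Z)=\Map(C^*(Z;\Z),A)\times_{\prod_p\Map(C^*(Z;\Z),A/p)}
\prod_p\Map(X_p,\wh Z_p).
\label{hd}
\end{equation}

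\subsection{The functor $h_D$}

\subsubsection{}
\begin{lem}{em}
1. Let $Z\in\CN$, let $\pi$ be a finitely generated abelian group, and let
$n\geq1$. If $Z'$ is the fibre of a map $Z\to K(\pi,n+1)$, then $h_D(Z')$ is the
fibre of $h_D(Z)\to h_D(K(\pi,n+1))$.

2. Let $\{Z_s\}$ be a tower of such fibrations starting from the point, with
finitely many for each $n$. Then $Z=\lim Z_s$ belongs to $\CN$, and
$\Phi(Z)=\colim\Phi(Z_s)$.
\end{lem}

\begin{proof}
Integral cochains take the fibre square in~1 to a pushout, by the
Eilenberg--Moore theorem. They take the limit in~2 to a colimit, because
cohomology stabilizes in each degree. The same follows for cochains over $\F_p$
and over $k$. By Theorem~\ref{mandell}(1) it follows for the functor
$Z\mapsto\wh Z_p\in\CS_p^{\op}$, and hence for $\Phi$.
\end{proof}

\subsubsection{}
\begin{lem}{rigid}
{\rm (cf.~\cite{M2}, Section~3)}
Let $B,C\in\Alg(\Z)$, and suppose that the cotangent complex of $B/p$ over $\F_p$
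vanishes. Put $C^\wedge_p=\lim C/p^j$. Then
$\Map(B,C^\wedge_p)\to\Map(B,C/p)$ is an equivalence.
\end{lem}

\begin{proof}
The map $C/p^{j+1}\to C/p^j$ is a pullback of the zero section
$C/p\to C/p\oplus(C/p)[1]$ of a trivial square zero extension. By the hypothesis
on the cotangent complex, $\Map(B,-)$ takes this section to an equivalence.
\end{proof}

\subsubsection{}
\label{lift}
Put $C^*(X_p;\Z_p)=\lim C^*(X_p;\Z/p^j)$. This algebra is $p$-complete, with
reduction $C^*(X_p;\F_p)$. By Theorem~\ref{mandell}(3) and Lemma~\ref{rigid},
$\theta_p$ lifts to an equivalence
$$ A^\wedge_p\simeq C^*(X_p;\Z_p). $$
Apply the lemma also to $B=C^*(Z;\Z)$. It shows that in~(\ref{hd}) we may replace
$A/p$ by $A^\wedge_p$. A map $g:X_p\to\wh Z_p$ is then sent to
$g^*:C^*(Z;\Z)\to C^*(X_p;\Z_p)$.

\subsubsection{}
Let $E=K(\pi,n)$, where $n\geq1$ and $\pi$ is a finitely generated abelian group.
Put $L(\pi,n)=\RHom(\pi,\Z)[-n]$. The fundamental class of $E$ is a map of
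complexes $\iota:L(\pi,n)\to C^*(E;\Z)$.

\begin{lem}{kpin}
Restriction along $\iota$ gives an equivalence between $h_D(E)$ and the space
$\Map_\Z(L(\pi,n),A)$ of maps of complexes.
\end{lem}

\begin{proof}
Write $L=L(\pi,n)$, $C=C^*(E;\Z)$ and $A^\wedge=\prod_pA^\wedge_p$. The square
$$\begin{CD}
A @>>> A^\wedge\\
@VVV @VVV\\
A_\Q @>>> (A^\wedge)_\Q
\end{CD}$$
is cartesian. Together with~\ref{lift}, this gives
\begin{align*}
h_D(E)&=\Map(C,A_\Q)\times_{\Map(C,(A^\wedge)_\Q)}\prod_p\Map(X_p,\wh E_p),\\
\Map_\Z(L,A)&=\Map_\Z(L,A_\Q)\times_{\Map_\Z(L,(A^\wedge)_\Q)}
\prod_p\Map_\Z(L,C^*(X_p;\Z_p)).
\end{align*}
Restriction along $\iota$ maps the first fibre product to the second term by
term. It is an equivalence on the two rational terms, since $C_\Q$ is the free
$E_\infty$-algebra over $\Q$ on $L_\Q$.

On the last term the map is $g\mapsto g^*\iota$. To see that it is an
equivalence, we may assume that $\pi$ is $\Z$ or cyclic of prime power order.
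Then $\wh E_p$ is the tower $\{K(\Z/p^j,n)\}_j$, or a space $K(\Z/p^j,n)$, or a
point. In each case the assertion says that Eilenberg--Mac Lane spaces represent
cohomology.
\end{proof}

\subsection{Full faithfulness}
Let $D=\Phi(X)$. By Lemma~\ref{kpin}, the map $\Map(X,Z)\to h_D(Z)$ is an
equivalence for $Z=K(\pi,n)$. Every $Z\in\CN$ is the limit of a tower as in
Lemma~\ref{em}. So the map is an equivalence for all $Z\in\CN$.

\subsection{Essential surjectivity}
Let $D\in\CD$ be arbitrary, and put $T_p=|X_p|$. Proposition~\ref{finiteness}
applies to each $X_p$.

\subsubsection{}
\label{relative}
A point $\xi\in h_D(Z)$ gives a map $C^*(Z;\Z)\to A$, whose fibre we denote by
$M$. It also gives maps $T_p\to|\wh Z_p|$, whose fibres we denote by $V_p$.
By~\ref{lift} and Proposition~\ref{finiteness},
\begin{equation}
H^*(M\otimes N)=H^*(|\wh Z_p|,T_p;N)
\label{rel}
\end{equation}
for every finite abelian $p$-group $N$.

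The groups $\pi_jV_p$, $j\geq1$, are topologically finitely generated pro-$p$
groups with a continuous action of $\pi_1T_p$. In particular, their
homomorphisms to finite groups are continuous.

For $n\geq1$, call $\xi$ {\em $n$-connected} if $M/p$ lies in degrees $\geq n+1$
for all $p$. We claim that this holds if and only if all $V_p$ are
$(n-1)$-connected. One direction is~\ref{hurewicz}. Conversely, let $\xi$ be
$n$-connected. The map $T_p\to|\wh Z_p|$ is injective on $H^1(-;\F_p)$, so it is
surjective on the pro-$p$ groups $\pi_1$. Thus $V_p$ is connected. Its first
nonzero homotopy group $\pi_jV_p$ admits a nonzero $\pi_1T_p$-invariant
homomorphism to $\F_p$. Hence $j\geq n$ by~\ref{hurewicz} and~(\ref{rel}).

\subsubsection{}
\begin{lem}{step}
Let $\xi\in h_D(Z)$ be $n$-connected. There exist a finitely generated abelian
group $\pi$, a map $Z\to K(\pi,n+1)$ with fibre $Z'$, and an $n$-connected lift
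$\xi'\in h_D(Z')$ of $\xi$, whose fibres $V'_p$ satisfy
$$ \pi_nV'_p=\Gamma_2\pi_nV_p\quad\text{for all }p. $$
\end{lem}

\begin{proof}
The complex $M$ has finitely generated cohomology groups. Its dual
$\RHom(M,\Z)$ has no homology in degrees $\leq n$. Let $\pi$ be the homology of
the dual in degree $n+1$. Dualizing the projection $\RHom(M,\Z)\to\pi[n+1]$, we
obtain a map $u:L(\pi,n+1)\to M$. It induces isomorphisms
\begin{equation}
\Hom(\pi,N)\cong H^{n+1}(M\otimes N)
\label{univ}
\end{equation}
for all finite abelian groups $N$.

The map $u$ amounts to a map $\kappa:Z\to K(\pi,n+1)$ together with a
null-homotopy of the image of $\kappa^*\iota$ in $A$. Let $Z'$ be the fibre of
$\kappa$. By Lemmas~\ref{em} and~\ref{kpin}, the null-homotopy defines a lift
$\xi'\in h_D(Z')$.

For each $p$ we now have a fibre sequence
$$ V'_p\lra V_p\lra K(\pi\otimes\Z_p,n). $$
It gives a $\pi_1T_p$-invariant homomorphism $\rho:\pi_nV_p\to\pi\otimes\Z_p$.
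Under~\ref{hurewicz}, $\rho$ corresponds to the relative class defined by
$\kappa$ and by its null-homotopy on $T_p$. By construction this class is the
$p$-completion of $u$.

So, by~(\ref{rel}) and~(\ref{univ}), composition with $\rho$ is a bijection
$$ \Hom(\pi\otimes\Z_p,N)\lra\Hom(\pi_nV_p/\Gamma_2\pi_nV_p,N) $$
for every finite abelian $p$-group $N$. The group $\pi_nV_p/\Gamma_2\pi_nV_p$ is
a finitely generated $\Z_p$-module. (For $n=1$ it is abelian, because the inner
automorphisms of $\pi_1V_p$ come from $\pi_1T_p$.) Hence $\rho$ is surjective
with kernel $\Gamma_2\pi_nV_p$. The homotopy sequence of the fibration completes
the proof.
\end{proof}

\subsubsection{}
Let $\xi\in h_D(Z)$ be $n$-connected. By (N), there is $c$ such that the action
of $\pi_1T_p$ on $\pi_nT_p$ has class $\leq c$ for all $p$. Let $c'$ be the class
of the action of $\pi_1Z$ on $\pi_{n+1}Z$. The exact sequence
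$$ \pi_{n+1}|\wh Z_p|\lra\pi_nV_p\lra\pi_nT_p $$
shows that $\Gamma_{c+c'+1}\pi_nV_p=1$ for all $p$. So $c+c'$ applications of
Lemma~\ref{step} produce an $(n+1)$-connected lift of $\xi$.

The unique point of $h_D(\mathrm{pt})$ is $1$-connected, since $A$ is connected.
Starting from it we obtain a tower $\{Z_s\}$ as in Lemma~\ref{em}(2), and hence a
map $\Phi(Z)\to D$ with $Z=\lim Z_s$.

Its component $C^*(Z;\Z)\to A$ is an equivalence modulo every prime. Both sides
have finitely generated cohomology groups, so it is an equivalence. The
components $X_p\to\wh Z_p$ are then equivalences by Theorem~\ref{mandell}(1).
This completes the proof of Theorem~\ref{gluing}, and of Theorem~\ref{main}.
\qed

\section{Application: recognition of cochain algebras}
\label{appl}

From now on $I$ is a point. Call $A\in\Alg(\Z)$ a {\em Fermat algebra} if it is
connected of finite type and nilpotent, and $R_p(K,A)$ is $p$-Boolean for all $p$
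and all finite complexes $K$.

\subsection{Classification}
The Main Theorem of~\cite{M2} states that two spaces in $\CN$ with equivalent
integral cochain algebras are equivalent. Combining it with Theorem~\ref{main}
gives the following.

\subsubsection{}
\begin{cor}{classif}
Integral cochains define a bijection between the homotopy types of connected
nilpotent spaces of finite type and the equivalence classes of Fermat algebras.
\end{cor}

\subsubsection{}
\begin{cor}{factors}
Let $X\in\CN$. Every retract of $C^*(X;\Z)$ is the cochain algebra of a space in
$\CN$. If $C^*(X;\Z)\simeq A_1\otimes A_2$ with $A_1,A_2$ connected of finite
type, then $A_j\simeq C^*(X_j;\Z)$ for some $X_j\in\CN$, and
$X\simeq X_1\times X_2$.
\end{cor}

\begin{proof}
Let $A$ be the retract or one of the factors. The map
$R_p(K,A)\to R_p(K,C^*(X;\Z))$ is injective. For a factor this follows from the
K\"unneth formula over $\F_p$. The map is natural in $K$, so $A$ is a Fermat
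algebra. Now apply Corollary~\ref{classif}.
\end{proof}

\subsection{Algebras of finite dimension}

\subsubsection{}
\begin{prop}{bounded}
Let $A$ be connected of finite type, with $H^i(A/p)=0$ for all $p$ and all $i>d$.
Then in condition (c) of Theorem~\ref{main} it suffices to require that
$R_p(K,A)$ be $p$-Boolean for finite complexes $K$ of dimension $\leq d$.
\end{prop}

\begin{proof}
The proof of Proposition~\ref{spheres} uses only a sphere of dimension $m\leq d$.
It remains to show that the maps $\varepsilon$ and $F\varepsilon$ of~\ref{c-a}
are homotopic. By~(\ref{adj}) they correspond to two maps $T\to T$.

The $d$-skeleton $T^d$ of a CW model of $T$ is a filtered union of finite
complexes of dimension $\leq d$. By Proposition~\ref{descent}, applied to
$T^d\otimes A/p$, the two maps are homotopic on $T^d$. So they are homotopic as
maps $T\to\tau_{\leq d}T$.

Finally, $H^i(T;\pi)=0$ for $i>d$ and every finitely generated $\Z_p$-module
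$\pi$. Obstruction theory along the refined Postnikov tower shows that
$[T,T]\to[T,\tau_{\leq d}T]$ is injective.
\end{proof}

\subsection{Ring spectra}
Let $\Sph$ be the sphere spectrum. The algebra $\Sph^X$ of spherical cochains is
the basis of Yuan's model~\cite{Y}. The standard deformation argument, compare
\cite{Y,BS}, transfers our criterion to it.

\subsubsection{}
\begin{cor}{spectra}
Let $R$ be an $E_\infty$-ring whose underlying spectrum is finite. Then
$R\simeq\Sph^X$ for some $X\in\CN$ with finitely generated total homology if and
only if $R\otimes_\Sph\Z$ is a Fermat algebra.
\end{cor}

\begin{proof}
For such an $X$ the spectrum $\Sph^X$ is finite, and
$\Sph^X\otimes_\Sph\Z=C^*(X;\Z)$. So the condition is necessary.

Conversely, Theorem~\ref{main} gives $X\in\CN$ with
$R\otimes_\Sph\Z\simeq C^*(X;\Z)$. Its total homology is finitely generated.
Put $R'=\Sph^X$. Then $R'=\lim R'\otimes_\Sph\tau_{\leq n}\Sph$, and the steps of
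this tower are square zero extensions by $R'\otimes_\Sph(\pi_n\Sph)[n]$
(see~\cite{HA}, \S7.4.1). The groups $\pi_n\Sph$ are finite for $n>0$. The
cotangent complex of $R\otimes_\Sph\F_p$ over $\F_p$ vanishes for all $p$, by
Theorem~\ref{mandell}(3). So the map $R\to R'\otimes_\Sph\Z$ lifts to a map of
$E_\infty$-rings $R\to R'$. This is a homology equivalence of finite spectra.
\end{proof}

\subsection{Algebras which are not realizable}
Let $X\in\CN$ carry an action of $\Z/p$ with generator $\varphi$. Let $X\to Y$ be
an equivariant map to a space $Y\in\CN$ with trivial action, inducing an
isomorphism on $\Z[1/p]$-homology. Let $W$ be the unramified extension of $\Z_p$
of degree $p$, on which the generator of $\Z/p$ acts by the Frobenius. Put
$$ B=C^*(X;W)^{h\Z/p}. $$
By Galois descent $B\otimes_{\Z_p}W\simeq C^*(X;W)$. So the cone of
$C^*(Y;\Z_p)\to B$ has finite cohomology groups. Define
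$$ A=B\times_{B[1/p]}C^*(Y;\Z[1/p]). $$
The map $C^*(Y;\Z)\to A$ has the same cone. One has $A/p=B/p$, and
$A/\ell=C^*(Y;\F_\ell)$ for primes $\ell\neq p$. Thus $A$ is connected of finite
type.

Moreover $A\otimes k\simeq C^*(X;k)$, and the Frobenius of $k$ acts on
$\Map(A/p,k)=|\wh X_p|$ by $\varphi^{\pm1}$. By Proposition~\ref{descent},
$R_p(K,A)$ is $p$-Boolean if and only if $\varphi$ acts trivially on
$[K,|\wh X_p|]$. If this fails for some finite $K$, then by~\ref{b-c} the algebra
$A$ is not the cochain algebra of any space.

\subsubsection{}
\begin{exa}{ex1}
Let $X=K(\Z/p^2,n)$ with $n\geq2$, let $\varphi$ be multiplication by $1+p$, and
let $Y$ be a point. Then $\varphi$ acts trivially on $H^*(X;\F_p)$. So for every
prime $\ell$ there is an isomorphism $H^*(A/\ell)\cong H^*(X;\F_\ell)$ preserving
products and Steenrod operations. In particular $P^0=\id$. However,
$R_p(S^n,A)$ is not $p$-Boolean. Thus the condition of Mandell's Characterization
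Theorem is not sufficient over $\Z$.
\end{exa}

\subsubsection{}
\begin{exa}{ex2}
Let $q=p^s$ with $s\geq1$. Let $Y=K(\Z,2)$ and $X=Y\times K(\Z/p,2q)$. Take a
simplicial $\F_p$-vector space as a model of the second factor, choose a cocycle
representing the $q$-th power of the fundamental class of $Y$, and put
$\varphi(x,y)=(x,y+x^q)$.

The ring $R_p(K,A)$ is $p$-Boolean if and only if $x^q$ vanishes modulo $p$ for
all $x\in H^2(K;\Z_p)$. This holds for all suspensions, for all products of
spheres, and for all complexes of dimension $<2q$. It fails for
$K=\mathbb{CP}^q$. So in Theorem~\ref{intro-th} one cannot restrict $K$ to
spheres and tori, or to complexes of a dimension bounded independently of $A$.
\end{exa}

\end{document}
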